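\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{observation}[theorem]{Observation}

\DeclareMathOperator{\type}{type}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\codim}{codim}
\newcommand{\m}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\E}{\mathcal E}
\newcommand{\OO}{\mathcal O}
\newcommand{\T}{\mathcal T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}

\title[Exponential Lower Bounds for Betti Numbers]{Exponential Lower Bounds for Betti Numbers over a Hypersurface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
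Let $f$ be a form whose singular locus has codimension $c$. Buchweitz, Greuel and Schreyer conjectured that a non-free maximal Cohen-Macaulay module over the hypersurface $f=0$ has rank and type at least about $2^{c/2}$. We prove that both are exponential in $c$ for every such module generated in a single degree, over any field and uniformly in the degree of $f$. In particular, the rank of an Ulrich bundle on a smooth hypersurface is exponential in the dimension. In positive characteristic we obtain an exponential bound for all non-free maximal Cohen-Macaulay modules, at a rate depending on the degree and the characteristic. The method also applies to the Buchsbaum-Eisenbud-Horrocks problem: in positive characteristic, the sum of the first $m$ Betti numbers of any ideal of codimension at least $m$ grows faster than every polynomial in $m$.
\end{abstract}

\maketitle

\section{Introduction}

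Let $S=k[x_1,\dots,x_n]$ be a polynomial ring over a field, and write $b_i(M)$ for the Betti numbers of a graded $S$-module $M$. If $M$ is Cohen-Macaulay, its last non-zero Betti number is its \emph{type}. Dao and Schweig \cite{DS} compared the type of a Stanley-Reisner ring with its codimension, and were led to sharp lower bounds for the Betti numbers of ideals with linear resolution. Their bounds, like most in the subject, draw their strength from the codimension of the module. For a module supported on a hypersurface that codimension is one, yet the type is expected to be enormous if the hypersurface has few singularities. The main purpose of this paper is to prove that it is.

Let $f\in S$ be a non-zero form of degree $d\geq 2$, and put $A=S/(f)$. Throughout, $c$ denotes the codimension in $S$ of the ideal
\[
J_f=(f,\partial f/\partial x_1,\dots,\partial f/\partial x_n).
\]
Thus $c=n$ exactly when $f$ defines a smooth projective hypersurface. Suppose $c\geq 3$, so that $A$ is a domain, and let $M$ be a non-free maximal Cohen-Macaulay (MCM) $A$-module. The conjectures of Buchweitz, Greuel and Schreyer \cite{BGS} predict that
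\[
\rank M\geq 2^{\lfloor (c-3)/2\rfloor}\qquad\text{and}\qquad \type M\geq 2^{\lfloor (c-1)/2\rfloor}.
\]
These are the exact minima for quadrics over $\C$. For arbitrary $f$ there is the linear bound $\rank M\geq (c-2)/2$ of Bruns \cite{Bruns}, and Erman \cite{ErmanMF} has proved the conjecture for certain generic polynomials. The most studied case is that of \emph{Ulrich modules}, the MCM modules with a linear resolution over $S$. They always exist \cite{HUB}, and their least rank is the Ulrich complexity of \cite{BES}. Even for them, the published bounds we know of that cover all degrees grow at most linearly in $c$ (see, for instance, \cite{LR}).

Our main result is the following, where $H_M$ denotes the Hilbert series.

\begin{theorem}\label{intro1}
Assume $c\geq 3$, and let $M$ be a non-free graded MCM $A$-module.
\begin{enumerate}
\item (Linear resolution) If $M$ is Ulrich, then $\type M\geq 2^{c/6-1}$.
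\item (One generating degree) If $M$ is generated in a single degree, then
\[
\type M\geq 2^{c/7-1}\qquad\text{and}\qquad \rank M\geq 2^{c/17-8}.
\]
\item (Hilbert series) If $H_M/H_A$ is not a Laurent polynomial, then $\type M\geq 2^{c/(14d)-1}$.
\item (Positive characteristic) If $k$ has characteristic $p>0$, then $\type M\geq 2^{c/(2pd)-1}$, with no further assumption on $M$.
\end{enumerate}
\end{theorem}

Parts (1) and (2) depend on neither the field nor the degree. Part (4) holds without any grading, see Theorem \ref{local}. In geometric terms, (1) and (2) give:

\begin{corollary}
Every Ulrich bundle on a smooth hypersurface of dimension $m\geq 1$ and degree $d\geq 2$ has rank at least
\[
\max\{2^{m/17-8},\ 2^{m/6-1}/d\}.
\]
\end{corollary}

In the last part of the paper we return to ideals, now with no assumption on the resolution. The Buchsbaum-Eisenbud-Horrocks conjecture asks for $b_i(S/I)\geq\binom{\codim I}{i}$. Walker \cite{Walker} and VandeBogert and Walker \cite{VW} proved the resulting bound on the sum of \emph{all} the Betti numbers, but their theorem does not say where in the resolution the large ones occur. Individual bounds are known under hypotheses such as linearity or low regularity \cite{DS,ErmanBEH}. For the beginning of an arbitrary resolution, the bounds surveyed in \cite{BG}, notably the Syzygy Theorem \cite{EG}, are polynomial. We prove that the true growth is faster. Logarithms are to base two.

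\begin{theorem}\label{intro2}
For each prime $p$ there is an $\epsilon>0$ with the following property. Let $R$ be a regular local ring, or a standard graded polynomial ring, of characteristic $p$, and let $I$ be a proper (homogeneous) ideal. Put $B_m=b_0(R/I)+\dots+b_m(R/I)$ and $\mu=b_1(R/I)+2$. Then for $2\leq m\leq\codim I$,
\[
\log B_m\geq\epsilon\sqrt{\frac{m}{\log m}}\qquad\text{and}\qquad \log B_m\geq\frac{\epsilon\, m}{\log\mu\,\log\log\mu}.
\]
\end{theorem}

Neither conjecture is settled here. Theorem \ref{intro1} gives the predicted exponential growth but not the predicted rate, and in characteristic zero it does not cover all modules. We do not know whether Theorem \ref{intro2} holds in characteristic zero.

All the proofs descend from Walker's idea of estimating the homology of a tensor square in two ways. We use cyclic tensor powers with more factors. From above, the homology is controlled by an annihilator that does not depend on the number $q$ of factors. From below, the cyclic symmetry forces it to grow like $q^c$. A sufficiently large $q$ absorbs the gap between the two estimates.

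Section \ref{s:background} contains the upper estimate. In Section \ref{s:cyclic} we prove a general inequality for graded matrix factorizations and apply it to linear resolutions. Section \ref{s:rank} treats modules generated in one degree, and Section \ref{s:charp} deals with positive characteristic.

\section{Background and preliminary results}\label{s:background}

We use the following facts from \cite{Eis}. Let $M$ be a non-zero graded MCM $A$-module without free summands. Its minimal resolution over $S$ has the form
\[
0\to P_1=\bigoplus_{i=1}^bS(-s_i)\xrightarrow{\ \phi\ }P_0=\bigoplus_{i=1}^bS(-a_i)\to M\to 0,
\]
so $b=\type M$. There is a map $\psi\colon P_0\to P_1$ of degree $d$ with $\phi\psi=f$ and $\psi\phi=f$, and both matrices have entries in the homogeneous maximal ideal $\m$. Modulo $f$ they form a $2$-periodic free resolution of $M$, and their transposes form an exact complex as well. Conversely, every such \emph{matrix factorization} presents an MCM module without free summands. The same holds over a power series ring. We set
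\[
K_M(u)=(1-u)^nH_M(u)=\sum_i u^{a_i}-\sum_i u^{s_i}.
\]
If $A$ is a domain, comparing multiplicities gives $d\rank M=\sum_i(s_i-a_i)$.

\begin{observation}\label{reduce}
To prove parts (1)--(3) of Theorem \ref{intro1}, we may discard free summands, which changes $K_M$ by a multiple of $1-u^d$. We may also assume that $k$ is algebraically closed and that $n=c$. Indeed, a general $\PP^{c-1}\subset\PP^{n-1}$ misses the singular locus, so by Bertini's theorem it cuts out a smooth hypersurface. Restricting $\phi$ and $\psi$ to it changes none of the numbers $b,a_i,s_i$.
\end{observation}

Unless we say otherwise, a \emph{complex} is a $\Z/2$-graded complex of finitely generated free modules. Bounded $\Z$-graded complexes are regarded as complexes by reducing degrees modulo two, and tensor products obey the usual sign rule. We write $\ell$ for length, and $h(D)$ for the length of the total homology of $D$.

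\begin{lemma}\label{upper}
Let $D$ be a complex over a Noetherian ring $R$. Let $J$ be an ideal of finite colength, generated by a regular sequence $g_1,\dots,g_j$ whose elements act null-homotopically on $D$. Then
\[
2^jh(D)\leq\rank D\cdot\ell(R/J).
\]
If $D$ and the homotopies are $\Z$-graded, then also $\ell(H_i(D))\leq\rank D_i\cdot\ell(R/J)$ for all $i$.
\end{lemma}

\begin{proof}
Since $g_1$ is zero on homology, we have exact sequences
\[
0\to H_i(D)\to H_i(D/g_1D)\to H_{i-1}(D)\to 0.
\]
The other homotopies descend to $D/g_1D$. By induction, $H_i(D)$ embeds in $H_i(D/JD)$ and $h(D/JD)=2^jh(D)$.
\end{proof}

\begin{observation}\label{jacobian}
Let $P$ and $P'$ be $\Z/2$-graded free modules with odd endomorphisms $\delta$ and $\delta'$, where $\delta^2=\lambda f$ and $(\delta')^2=-\lambda f$ for some $\lambda\in k^\times$. Then $P\otimes P'$ is a complex, and $J_f$ acts on it null-homotopically. Differentiating the matrix identity $\delta^2=\lambda f$ shows that $(\partial\delta/\partial x_i)\otimes 1$ is a homotopy for $\lambda\,\partial f/\partial x_i$. If $\pi_0$ is the projection to the even part of $P$, then $\delta\pi_0\otimes1$ is a homotopy for $\lambda f$.
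\end{observation}

\section{Cyclic tensor powers and linear resolutions}\label{s:cyclic}

Cyclic tensor powers were used to construct Adams operations by Atiyah \cite{Atiyah} and, for matrix factorizations, by Brown, Miller, Thompson and Walker \cite{BMTW}. The $q$-th tensor power of a factorization of $f$ is a factorization of $qf$. We weight the factors by roots of unity so as to get a complex instead. This breaks the cyclic symmetry, but the grading can be used to repair it. The Euler characteristic below is an elementary relative of the equivariant index formula of \cite{PV}.

\begin{theorem}\label{key}
Let $M$ be a non-zero graded MCM $A$-module of type $b$ without free summands. Let $q\geq2$ be an integer that is invertible in $k$, and let $\zeta\in\C$ be such that $\zeta^d$ is a primitive $q$-th root of unity. Then
\[
(2b)^q\geq|K_M(\zeta^q)|\left(\frac{2}{d\,|1-\zeta|}\right)^c.
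\]
\end{theorem}

\begin{proof}
As in Observation \ref{reduce}, assume that $k$ is algebraically closed and $n=c$. Fix a primitive $q$-th root of unity $\eta\in k$. View $\phi$ and $\psi$ as odd endomorphisms of $P=P_0\oplus P_1$, so that $\phi^2=\psi^2=0$ and $\phi\psi+\psi\phi=f$. On $D=P^{\otimes q}$, let $\phi_a$ and $\psi_a$ denote their actions on the factor $a\in\Z/q$, and put
\[
\partial=\sum_a\phi_a+\sum_a\eta^a\psi_a .
\]
Odd operators on different factors anticommute, so $\partial^2=\sum_a\eta^af=0$. The ideal $J_f$ is $\m$-primary and generated in degrees at most $d$. Hence it contains a regular sequence of $c$ forms of degree $d$. By Lemma \ref{upper} and Observation \ref{jacobian},
\begin{equation}\label{e:up}
h(D)\leq(2b)^q(d/2)^c.
\end{equation}

Let $\sigma$ be the cyclic permutation of the factors, with signs, such that $\sigma\phi_a=\phi_{a+1}\sigma$ and $\sigma\psi_a=\psi_{a+1}\sigma$. Decompose $D$ into pieces indexed by triples $(i,t,j)$, where $i$ is the number of factors from $P_1$, the internal degree is $t$, and $\sigma$ acts by $\eta^j$. The first sum in $\partial$ sends $(i,t,j)$ to $(i-1,t,j)$, and the second sends it to $(i+1,t+d,j-1)$. Give the piece $(i,t,j)$ the degree
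\[
(\iota,w,\gamma)=(i,\ 2t-di,\ t+dj)\in\Z/2\times\Z\times\Z/qd.
\]
Then $\partial$ is homogeneous of degree $(1,d,0)$, and the variables have degree $(0,2,1)$. For a finitely generated $S$-module $V$ with such a grading, put
\[
\chi_V(z)=\sum(-1)^\iota\zeta^\gamma z^w\dim_kV_{\iota,w,\gamma}.
\]
A finite graded free resolution of $V$ shows that $(1-\zeta z^2)^c\chi_V(z)$ is a Laurent polynomial. As $\zeta\neq1$, the rational function $\chi_V$ is regular at $z=1$.

Let $Z$, $B$ and $H$ be the cycles, boundaries and homology of $D$. Then $\chi_D=\chi_Z-z^{-d}\chi_B$ and $\chi_Z=\chi_B+\chi_H$. Setting $z=1$, and using that $D$ is free, we get
\begin{equation}\label{e:low}
h(D)\geq|\chi_H(1)|=|\chi_D(1)|=\frac{|\chi_{D/\m D}(1)|}{|1-\zeta|^c}.
\end{equation}

It remains to show that $\chi_{D/\m D}(1)=K_M(\zeta^q)$. Choose a homogeneous basis of $P$. Up to sign, $\sigma$ permutes the corresponding basis tensors. On the span of an orbit of size $s>1$, the eigenvalues of $\sigma$ are simple and form a coset of the $s$-th roots of unity. The corresponding numbers $\zeta^{dj}$ add up to zero, so the orbit contributes nothing. The remaining tensors are the $v^{\otimes q}$, for $v$ in the basis. If $v\in P_0$ has degree $a_i$, the contribution is $\zeta^{qa_i}$. If $v\in P_1$ has degree $s_i$, then $v^{\otimes q}$ has parity $q$ and eigenvalue $(-1)^{q-1}$, so the contribution is $-\zeta^{qs_i}$. This proves the claim, and the theorem follows from \eqref{e:up} and \eqref{e:low}.
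\end{proof}

From now on let $\omega=\exp(2\pi\sqrt{-1}/d)$. If $a\geq1$ is prime to $q$, we may take $\zeta=\exp(2\pi\sqrt{-1}\,a/(qd))$. Then $|1-\zeta|\leq2\pi a/(qd)$, and so
\begin{equation}\label{e:main}
(2b)^q\geq|K_M(\omega^a)|\left(\frac{q}{\pi a}\right)^c.
\end{equation}
The degree $d$ has cancelled from the exponential factor.

\begin{proof}[Proof of Theorem \ref{intro1}(1) and (3)]
If $M$ is Ulrich, then up to a shift $K_M=b(1-u)$, and $b=d\rank M$. Hence $|K_M(\omega)|=2b\sin(\pi/d)\geq4b/d>1$. One of $q=8$ and $q=9$ is invertible in $k$, and both satisfy $q/\pi>2^{q/6}$. Now (1) follows from \eqref{e:main} with $a=1$.

In (3), $K_M$ is non-zero in $\Z[u]/(u^d-1)$. By Parseval's identity, the mean of $|K_M|^2$ over the $d$-th roots of unity is at least $1$. Since $K_M(1)=0$ and $K_M$ has real coefficients, $|K_M(\omega^a)|\geq1$ for some $1\leq a\leq d/2$. By Bertrand's postulate there are two primes between $7a$ and $28a$. Let $q$ be one that is invertible in $k$. Then $q\leq14d$, and \eqref{e:main} gives $(2b)^q\geq2^c$.
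\end{proof}

The inequality also constrains linear resolutions in higher codimension.

\begin{corollary}
Let $N\neq0$ be a graded Cohen-Macaulay $S$-module of codimension $\kappa$ with a linear resolution. If $fN=0$, then for all $j$
\[
b_j(N)\geq\binom{\kappa}{j}\frac{2^{c/6}}{(2d^{1/8})^\kappa}.
\]
\end{corollary}

\begin{proof}
Up to a shift, $(1-u)^nH_N$ is a polynomial of degree $\kappa$ divisible by $(1-u)^\kappa$. So it equals $b_0(N)(1-u)^\kappa$, and $b_j(N)=\binom\kappa jb_0(N)$. Let $M$ be a high syzygy of $N$ over $A$. It is MCM without free summands, and $|K_M(\omega)|=b_0(N)|1-\omega|^\kappa\geq d^{-\kappa}$. The standard construction of an $A$-free resolution from an $S$-free one \cite[Section 7]{Eis} gives $2\type M\leq\sum_jb_j(N)=2^\kappa b_0(N)$. Apply \eqref{e:main} with $a=1$ and $q\in\{8,9\}$.
\end{proof}

\begin{remark}
When $d$ has a small prime factor $p$ and $k=\C$, topology gives a better bound for Ulrich modules. Let $X\subset\PP^{c-1}$ be smooth and put $v=\lfloor(c-2)/2\rfloor$. By the Lefschetz theorem, a linear $\PP^v\subset\PP^{c-1}$ can be homotoped into $X$. Pull the relation \eqref{e:K} below back to the topological $K$-ring $\Z[y]/(1-y)^{v+1}$ of $\PP^v$. This shows that $b$ lies in the ideal $(1+y+\dots+y^{d-1},(1-y)^v)$ of $\Z[y]$. Evaluating at a primitive $p$-th root of unity, we see that $p^{\lceil v/(p-1)\rceil}$ divides $b$. If $d$ is a prime larger than $c$, however, this says only that $d$ divides $b$, which puts no condition on the rank.
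\end{remark}

\section{Modules generated in a single degree}\label{s:rank}

In this section we prove Theorem \ref{intro1}(2). It is trivial for $c\leq7$. By Observation \ref{reduce}, we may therefore assume that $k$ is algebraically closed, that $f$ defines a smooth hypersurface $X\subset\PP^{c-1}$ of dimension $m=c-2\geq3$, and that $M$ has no free summands. Shift $M$ so that all $a_i=0$. The $i$-th column of $\phi$ has degree $s_i$ and the $i$-th row of $\psi$ has degree $d-s_i$, so $0<s_i<d$.

Let $\E$ be the vector bundle on $X$ defined by $M$, and let $r$ be its rank. The exact sequence
\begin{equation}\label{e:seq}
0\to\E(-d)\to\bigoplus_i\OO_X(-s_i)\to\OO_X^b\to\E\to0
\end{equation}
gives, with $y=[\OO_X(-1)]$, the relation
\begin{equation}\label{e:K}
[\E](1-y^d)=K_M(y)=\sum_i(1-y^{s_i})\quad\text{in }K_0(X).
\end{equation}
To use \eqref{e:main} we need a lower bound for $|K_M(\omega)|$ that does not involve $d$.

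\begin{lemma}\label{notsmall}
We have $\sum_is_i(d-s_i)\geq d^2$ and $|K_M(\omega)|\geq1/r$.
\end{lemma}

\begin{proof}
By the Grothendieck-Lefschetz theorem, $\det\E=\OO_X(g)$ for an integer $g$. The Chern character of \eqref{e:K} in degrees one and two gives
\[
rd=\sum s_i\qquad\text{and}\qquad 2gd=\sum s_i(d-s_i).
\]
Let $\mathcal K$ be the kernel of $\OO_X^b\to\E$. Since $\mathcal K^*$ and $\E$ are globally generated, so are $\mathcal K(g)=\bigwedge^{b-r-1}\mathcal K^*$ and $\E^*(g)=\bigwedge^{r-1}\E$. The modules of twisted global sections of $\mathcal K$ and $\E^*$ are the MCM modules generated by the columns of $\phi$ and by the rows of $\psi$, respectively. So the columns with $s_i\leq g$ generate the sheaf $\mathcal K$, and there are at least $b-r$ of them. Likewise the rows with $d-s_i\leq g$ generate $\E^*$, and there are at least $r$ of them.

If $2g<d$, these two sets of indices are disjoint, so exactly $r$ rows generate $\E^*$. Then $\E^*$ is a sum of twists of $\OO_X$ and $M$ is free, a contradiction. Thus $2g\geq d$, which is the first claim.

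Let $\theta_i\in(-\frac12,\frac12]$ be congruent to $s_i/d$ modulo $\Z$. Then $\sum\theta_i$ is an integer, and $\sum|\theta_i|\geq1$ by the first claim. Moreover,
\[
\operatorname{Re}K_M(\omega)=2\sum\sin^2\pi\theta_i\geq8\sum\theta_i^2,\qquad
\operatorname{Im}K_M(\omega)=-\sum\sin2\pi\theta_i.
\]
Suppose $\sum\theta_i=0$. The negative $\theta_i$ then add up to at most $-\frac12$, and there are fewer than $2r$ of them because $\sum s_i/d=r$. By Cauchy-Schwarz, $\operatorname{Re}K_M(\omega)\geq1/r$. If instead $\sum\theta_i\neq0$, the inequality $|\sin z-z|\leq z^2/2$ gives
\[
2\pi\leq|\operatorname{Im}K_M(\omega)|+2\pi^2\sum\theta_i^2\leq4|K_M(\omega)|.\qedhere
\]
\end{proof}

The type can be as large as $rd$, so a bound on the rank that is uniform in $d$ needs a separate argument. We carry out the idea of Theorem \ref{key} on $X$ itself, with a vanishing theorem in place of Lemma \ref{upper}.

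\begin{proposition}\label{rankbound}
If $q\geq2$ is invertible in $k$, then
\[
|K_M(\omega)|\left(\frac{q}{\pi e}\right)^m\leq e^{5(q+1)}r^q.
\]
\end{proposition}

\begin{proof}
Let $\zeta=\exp(2\pi\sqrt{-1}/(qd))$, and let $\eta\in k$ be a primitive $q$-th root of unity. Write $\E^{\otimes q}=\bigoplus_j\E_j$, where the cyclic permutation acts on $\E_j$ by $\eta^j$. Recall that the $q$-th Adams operation is the ring endomorphism of $K_0(X)$ that raises line bundles to their $q$-th powers. By the splitting principle and the orbit count in the proof of Theorem \ref{key}, it sends $[\E]$ to $\sum_j\zeta^{dj}[\E_j]$ in $K_0(X)\otimes\C$. Applying it to \eqref{e:K}, we see that the polynomial $U(t)=\sum_j\zeta^{dj}\chi(\E_j(t))$ satisfies
\[
U(t)-U(t-qd)=\sum_i\big(\chi(\OO_X(t))-\chi(\OO_X(t-qs_i))\big).
\]
Put $\alpha(t)=\dim_kA_t$, and define $V(t)$ by the power series expansion
\[
\sum_tV(t)u^t=\frac{K_M(u^q)}{1-u^{qd}}\cdot\frac{1-u^d}{(1-u)^c}.
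\]
Thus $V(t)-V(t-qd)=\sum_i(\alpha(t)-\alpha(t-qs_i))$. Since $\alpha(t)=\chi(\OO_X(t))$ for $t>d-c$, the function $V-U$ has period $qd$ on the integers $t\geq d$. The rational function $\sum_{t\geq0}U(t)u^t$ has no pole at $\zeta$. Multiplying by $1-u^{qd}$ and setting $u=\zeta$, we obtain for every integer $t_0\geq d$
\begin{equation}\label{e:residue}
K_M(\omega)\frac{1-\zeta^d}{(1-\zeta)^{m+2}}=\sum_{t=t_0}^{t_0+qd-1}\big(V(t)-U(t)\big)\zeta^t.
\end{equation}
We take $t_0=\lceil(m+q+1)d/2\rceil-m$, which is at least $d$, and bound the terms on the right.

The function $\alpha$ is non-decreasing and convex on $\Z$, as $A$ has depth at least two. Hence
\[
0\leq\alpha(t)-\alpha(t-qs_i)\leq\frac{s_i}{d}\big(\alpha(t+qd)-\alpha(t)\big).
\]
Summing over $i$ and telescoping gives $0\leq V(t)\leq r\,\alpha(t+qd)$.

Next, the $i$-th term of the periodic resolution of $M$ is generated in degrees at most $(i+1)d/2$. Its $q$-th tensor power sheafifies to a resolution of $\E^{\otimes q}$ whose $i$-th term is a sum of bundles $\OO_X(-v)$ with $v\leq(i+q)d/2$. If $t\geq t_0$ and $i\leq m-1$, then $t-v>d-c$, so $\OO_X(t-v)$ has no higher cohomology. Therefore $\E^{\otimes q}(t)$ has no higher cohomology, and neither do its summands $\E_j(t)$. It follows that $|U(t)|\leq h^0(\E^{\otimes q}(t))$. Projecting the first map in \eqref{e:seq} to $r$ suitable summands shows that $\E$ embeds in $\OO_X(d)^r$. Hence $|U(t)|\leq r^q\alpha(t+qd)$.

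For $t$ in the range of \eqref{e:residue} we have $t+qd+m\leq(m+5q+1)d/2$. Using $x^m/m!\leq e^x$, we get
\[
\alpha(t+qd)\leq d\binom{t+qd+m}{m}\leq d\,(d/2)^me^{m+5q+1}.
\]
Finally, $|1-\zeta^d|\geq4/q$ and $|1-\zeta|\leq2\pi/(qd)$. So \eqref{e:residue} yields
\[
|K_M(\omega)|\cdot\frac4q\left(\frac{qd}{2\pi}\right)^{m+2}\leq qd\cdot2r^q\cdot d\,(d/2)^me^{m+5q+1}.
\]
The powers of $d$ cancel, leaving $|K_M(\omega)|(q/(\pi e))^m\leq2\pi^2e^{5q+1}r^q$. As $2\pi^2<e^4$, we are done.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro1}(2)]
Choose $q\in\{8,9\}$ invertible in $k$. Since $r\leq b$, Lemma \ref{notsmall} and \eqref{e:main} give $(2b)^{q+1}\geq(q/\pi)^c$. For both values $q/\pi>2^{(q+1)/7}$, so $2b\geq2^{c/7}$.

Now choose $q\in\{24,25\}$ invertible in $k$. Lemma \ref{notsmall} and Proposition \ref{rankbound} give $(e^5r)^{q+1}\geq(q/(\pi e))^m$. For both values $q/(\pi e)>2^{(q+1)/17}$. Thus $r\geq e^{-5}2^{(c-2)/17}\geq2^{c/17-8}$.
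\end{proof}

\section{Positive characteristic and Betti numbers of ideals}\label{s:charp}

Euler characteristics can vanish, which is why the previous sections needed hypotheses on $M$. In characteristic $p$ they can be replaced by an inequality that allows no cancellation. For a $\Z$-graded complex $G$ we write $h_{\leq m}(G)=\sum_{i\leq m}\ell(H_i(G))$.

\begin{proposition}\label{smith}
Let $R=k[[x_1,\dots,x_j]]$, where $k$ has characteristic $p>0$, and let $G$ be a complex over $R$ with homology of finite length.
\begin{enumerate}
\item We have $p^jh(G)\leq h(G^{\otimes p})$.
\item If $G$ is $\Z$-graded, then $p^jh_{\leq m}(G)\leq h_{\leq p(m+j)}(G^{\otimes p})$ for all $m$.
\end{enumerate}
\end{proposition}

Part (1) is an algebraic form of Smith's inequality, and we claim no novelty for it. The link between the Tate construction on $p$-th tensor powers and the Frobenius goes back to Steenrod; see \cite{Kaledin} and \cite[Sections III.1 and IV.1]{NS}. For $p=2$, the link between tensor squares and the Frobenius is applied to Betti numbers in \cite{VW}. We give a full proof, as we need periodic complexes and truncations.

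\begin{proof}
Let $E$ be a $\Z/2$-graded complex of $R$-modules, not necessarily free, with an action of $C_p=\langle\sigma\rangle$. Put $\nu=1+\sigma+\dots+\sigma^{p-1}$. Let $\widehat H(E)$ be the total homology of $E((t))\oplus E((t))[1]$ with the differential
\[
(u,v)\mapsto(\partial u+t\nu v,\ (1-\sigma)u-\partial v).
\]
Short exact sequences give long exact sequences in $\widehat H$. Also $\widehat H$ vanishes on induced complexes $E'\otimes_kk[C_p]$, since for $E=k[C_p]$ the complex above is exact, hence contractible over $k((t))$. Finally,
\begin{equation}\label{e:tate}
\dim_{k((t))}\widehat H(E)\leq2h(E).
\end{equation}
To see this, let $W$ be the same complex with $E[[t]]$ in place of $E((t))$. Up to shift, $W/tW$ is the cone of $1-\sigma$, so $H(W)/tH(W)\subseteq H(W/tW)$ is spanned by at most $2h(E)$ cycles. By $t$-adic approximation these generate $H(W)$ over $k[[t]]$. Inverting $t$ gives \eqref{e:tate}.

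Consider the functor $\T(G)=\widehat H(G^{\otimes p})$ on all complexes over $R$. An exact sequence $0\to G'\to G\to G''\to0$ of complexes filters $G^{\otimes p}$ by the number of factors from $G'$. The extreme quotients are $(G')^{\otimes p}$ and $(G'')^{\otimes p}$. The others are induced, because $C_p$ acts freely on the proper non-empty sets of factors. We obtain a long exact sequence
\begin{equation}\label{e:les}
\cdots\to\T(G')\to\T(G)\to\T(G'')\to\T(G')\to\cdots.
\end{equation}
In particular $\T$ preserves direct sums, and so it is additive. An exact complex over the regular ring $R$ is contractible, so $\T$ kills it by \eqref{e:tate}. Consequently $\T$ kills null-homotopic maps.

Both $\T(R)$ and $\T(R[1])$ equal $R((t))^2$, and multiplication by $x\in R$ induces multiplication by $x^p$. Let $\Phi$ be $R((t))^2$ with this $R$-module structure. It is flat, because the Frobenius of $R$ is flat, and
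\[
\dim_{k((t))}(N\otimes_R\Phi)=2p^j\ell(N)
\]
for $N$ of finite length. A homology class of parity $i$ is a homotopy class of maps $R[i]\to G$. So there is a natural $k((t))$-linear map
\[
\rho_G\colon H(G)\otimes_R\Phi\to\T(G).
\]

We claim that $\rho_G$ is an isomorphism. This is clear if $G$ is exact or has zero differential. In general, choose a surjection $L\to G$, where $L$ is the sum of a contractible complex and a complex with zero differential, such that $H(L)\to H(G)$ is a minimal free cover. The kernel $G'$ has as its homology the first syzygy of $H(G)$. By induction on the projective dimension of the homology, $\rho_{G'}$ is an isomorphism. By flatness, $\T(G')\to\T(L)$ is then injective. So \eqref{e:les} identifies $\T(G)$ with its cokernel, which is $H(G)\otimes_R\Phi$. This proves the claim, and (1) follows from \eqref{e:tate}.

For (2), let $\overline G$ be a minimal free resolution of the truncation $\tau_{\leq m}G$, the quotient of $G$ that retains its homology in degrees at most $m$. As $R$ has global dimension $j$, the complex $\overline G$ vanishes above degree $m+j$. The natural map $G\to\overline G$ is onto in homology, so $\T(G)\to\T(\overline G)$ is onto. Since $\overline G^{\otimes p}$ vanishes above degree $p(m+j)$, the map $G^{\otimes p}\to\overline G^{\otimes p}$ factors equivariantly through $E=\tau_{\leq p(m+j)}(G^{\otimes p})$. Hence
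\[
2p^jh_{\leq m}(G)=\dim\T(\overline G)\leq\dim\widehat H(E)\leq2h(E).\qedhere
\]
\end{proof}

The next result implies Theorem \ref{intro1}(4) upon completion.

\begin{theorem}\label{local}
Let $k$ have characteristic $p>0$. Let $f\in\m^2$ be a non-zero polynomial of degree at most $d$, not necessarily homogeneous, and let $c$ be the codimension of $J_f$ in $\widehat S=k[[x_1,\dots,x_n]]$. Then every non-free MCM module over $\widehat S/(f)$ has type at least $2^{c/(2pd)-1}$.
\end{theorem}

\begin{proof}
Discard free summands, let $P$ be the corresponding matrix factorization, of total rank $2b$, and extend $k$ to an infinite field. Factoring out $n-c$ general linear forms gives a ring $R=k[[x_1,\dots,x_c]]$ in which $J_fR$ has finite colength. Then $c$ general linear combinations of the generators of $J_f$ form a system of parameters of $R$. By B\'ezout's theorem its colength is at most $d^c$.

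Let $G=P\otimes P^*\otimes R$ be the endomorphism complex of $P\otimes R$. Its differential has entries in the maximal ideal, so the identity is not a boundary, and $h(G)\geq1$. By Observation \ref{jacobian}, $J_fR$ acts null-homotopically on all tensor powers of $G$. Let $q$ be the power of $p$ with $d\leq q<pd$. Iterating Proposition \ref{smith}(1) and then applying Lemma \ref{upper}, we get
\[
q^c\leq h(G^{\otimes q})\leq(2b)^{2q}(d/2)^c.
\]
Thus $(2b)^{2q}\geq2^c$.
\end{proof}

We finish with ideals. The point is to restrict the resolution to a linear subspace of small dimension, where Proposition \ref{smith}(2) involves only its first terms. We use Lech's inequality \cite{Lech}: an ideal $\fa$ of finite colength in a regular local ring $R$ of dimension $j$ has multiplicity $e(\fa)\leq j!\,\ell(R/\fa)$.

\begin{theorem}\label{ideals}
In the setting of Theorem \ref{intro2}, let $L,t\geq1$ be integers and $q=p^L$. If $2q^2t\leq m\leq\codim I$, then
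\[
B_m^{\,pL}\,\big(1+b_1(R/I)\big)^t\geq2^{qt}.
\]
\end{theorem}

\begin{proof}
Localize at a minimal prime of $I$, complete, and extend the residue field. No Betti number increases. So we may assume that $R$ is a power series ring in at least $m$ variables over an infinite field, and that $I$ has finite colength. Write $b_1=b_1(R/I)$.

Put $j=qt$. Let $R'$ be the quotient of $R$ by all but $j$ of the variables, and let $\fa=IR'$. Let $G=F\otimes_RR'$, where $F$ is the minimal resolution of $R/I$. Then $H_0(G)=R'/\fa$. The ideal $\fa$ acts null-homotopically on $G$, since $I$ does so on $F$. A minimal reduction of $\fa$ is generated by a regular sequence and has colength $e(\fa)$. By Lemma \ref{upper},
\[
h_{\leq m}(G)\leq B_m\,e(\fa).
\]

Filtering $G^{\otimes p}$ by the homological degree of its first $p-1$ factors gives
\[
h_{\leq i}(G^{\otimes p})\leq B_m^{\,p-1}h_{\leq i}(G)\qquad\text{for }i\leq m.
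\]
Define $m_0=0$ and $m_{i+1}=p(m_i+j)$, so that $m_L=j(p+\dots+p^L)\leq2qj\leq m$. By Proposition \ref{smith}(2), $p^jh_{\leq m_i}(G)\leq B_m^{\,p-1}h_{\leq m_{i+1}}(G)$ for $i<L$. Combining these inequalities,
\[
q^j\,\ell(R'/\fa)\leq B_m^{(p-1)L}h_{\leq m}(G)\leq B_m^{\,pL}e(\fa).
\]

On the other hand, $\fa^i/\fa^{i+1}$ is generated by $b_1^i$ elements over $R'/\fa$. Lech's inequality for $\fa^t$ therefore gives
\[
t^je(\fa)\leq j!\,\ell(R'/\fa^t)\leq j!\,(1+b_1)^{t-1}\ell(R'/\fa).
\]
Hence $B_m^{\,pL}(1+b_1)^{t-1}\geq j^j/j!\geq2^{j-1}$, and $1+b_1\geq2$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro2}]
Note that $B_m\geq\mu\geq4$. Taking $t=pL$ in Theorem \ref{ideals} shows that $B_m\geq2^{q/2}$ whenever $2pLq^2\leq m$. If $m\geq2p^3$, choose the largest such $L$. Then $m<2p^3(L+1)q^2$ and $L+1\leq\log m$, so $q\geq\sqrt{m/(2p^3\log m)}$. This gives the first inequality. The values $m<2p^3$ are absorbed into $\epsilon$.

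For the second, let $q=p^L$ satisfy $2\log\mu\leq q<2p\log\mu$, and let $t=\lfloor m/(2q^2)\rfloor$. If $t=0$, then $\log B_m\geq\log\mu>m/(8p^2\log\mu)$. Otherwise $t\geq m/(4q^2)$, and Theorem \ref{ideals} gives $B_m^{\,pL}\geq2^{qt/2}$. So $\log B_m\geq m/(8pLq)$. Since $Lq$ is at most $\log\mu\log\log\mu$ times a constant depending only on $p$, the result follows.
\end{proof}

\end{document}
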